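\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\Trel}{T_{\mathrm{rel}}}
\newcommand{\Tmix}{T_{\mathrm{mix}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\norm}[1]{\|#1\|}

\title{Critical Slowing Down of the Swendsen-Wang Algorithm\\
on the Four-Dimensional Hierarchical Ising Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the Swendsen-Wang algorithm for the critical Ising model. Li and Sokal
showed that its relaxation time is at least of the order of the specific heat.
In four dimensions this bound is only polylogarithmic, whereas simulations
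indicate a power law, and Ossola and Sokal asked what mechanism is responsible
for the difference. We answer this question for Dyson's hierarchical lattice.
There are constants $a,\delta>0$ such that, for the critical model with $n$
spins in dimension $4\leq d\leq 4+\delta$: (i) the specific heat is
$O(\log n)$ for $d=4$ and $O(1)$ for $d>4$, (ii) the Swendsen-Wang algorithm
has relaxation time $\Omega(n^a)$, and (iii) the single-bond dynamics needs
$\Omega(n^a)$ sweeps. The Li-Sokal bound corresponds to the Kesten-Stigum bound
for a reconstruction problem on a tree, and the additional slowdown comes from
nonlinear reconstruction.
\end{abstract}

\section{Introduction}

Cluster algorithms are the standard way to simulate the Ising model near its
critical point, where local Markov chains become slow. In simulations they
reduce this critical slowing down but do not remove it. This paper is about the
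cause of the slowdown that remains.

Let $E$ be the set of pairs of an $n$-element vertex set, with couplings
$J_{xy}\geq0$. The ferromagnetic Ising model is the distribution
$\mu(\sigma)\propto\exp(\sum_{xy\in E}J_{xy}\sigma_x\sigma_y)$ on
$\{\pm1\}^n$. Its susceptibility and specific heat are
\[
\chi=\frac1n\Var\Big(\sum_x\sigma_x\Big),\qquad
C_H=\frac1n\Var\Big(\sum_{xy\in E}J_{xy}\sigma_x\sigma_y\Big).
\]
The Swendsen-Wang algorithm \cite{SW} updates $\sigma$ in two stages.
\begin{itemize}
\item \emph{Bond step:} open each pair $xy$ with $\sigma_x=\sigma_y$
independently with probability $p_{xy}=1-e^{-2J_{xy}}$. Call the result
$\omega\in\{0,1\}^E$.
\item \emph{Spin step:} give each cluster (connected component) of $\omega$ an
independent uniform sign.
\end{itemize}
If $\sigma\sim\mu$, then $\omega$ has the random-cluster distribution, and the
spin step samples $\sigma$ from its conditional law given $\omega$ \cite{ES}.
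The \emph{single-bond dynamics} is the chain on $\omega$ which resamples a
uniformly chosen coordinate given all the others. For either chain, the
relaxation time $\Trel$ is the inverse of the spectral gap. The total variation
mixing time satisfies $\Tmix\geq(\Trel-1)\ln2$ \cite[Theorem 12.5]{LP}.

Both chains mix in polynomial time on every graph, by a theorem of Guo and
Jerrum \cite{GJ}; see Feng, Guo and Zhang \cite{FGZ} for a recent improvement.
In the other direction, Li and Sokal \cite{LS} used the number of open bonds as
a test function to show that $\Trel=\Omega(C_H)$ for the Swendsen-Wang
algorithm. The same bound holds for the single-bond dynamics when time is
counted in sweeps of $|E|$ steps \cite{DGS}. If $\Trel\approx L^z$ and
$C_H\approx L^{\alpha/\nu}$ in a critical system of side $L$, the bound reads
$z\geq\alpha/\nu$.

Simulations of the Swendsen-Wang algorithm give much larger exponents. In three
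dimensions $z\approx0.46$ while $\alpha/\nu\approx0.17$ \cite{OS}. In four
dimensions $z\approx0.86$ while $\alpha=0$ \cite{CB}. Ossola and Sokal
\cite{OS} conclude that a second mechanism must be at work, and they call its
identification, together with the value of $z$, the central open problem in the
subject. Power laws beyond the Li-Sokal bound have been proved in mean-field
geometries. Long, Nachmias, Ning and Peres \cite{LNNP} showed that the critical
mixing time on the complete graph is $\Theta(n^{1/4})$, and Miao \cite{Miao}
obtained the lower bound $\Omega(n^{1/8})$ on some cubic graphs. In both cases
the magnetization has a quartic limit law on the scale $n^{3/4}$.

We consider Dyson's hierarchical model \cite{Dyson}, the classical setting for
rigorous renormalization \cite{BS,HHW}. (For Glauber dynamics on hierarchical
models, see Bauerschmidt and Bodineau \cite{BB}.) In the model of \emph{depth}
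$k$, the vertices are the $n=2^k$ leaves of a complete binary tree. A
\emph{block of level $j$} is the set of leaves below a node of height $j$. For a
real dimension $d>2$ and an inverse temperature $\beta>0$, put
\[
c=2^{1-2/d},\qquad \lambda=\frac{\sqrt c}{2},\qquad \kappa=\frac2c-1,\qquad
X_B=\sqrt\beta\,\lambda^j\sum_{x\in B}\sigma_x\quad\text{for $B$ of level $j$}.
\]
The Gibbs distribution is
\begin{equation}\label{eq:gibbs}
\mu(\sigma)\propto\exp\Big(\frac\kappa2\sum_{B\text{ of level}\geq1}X_B^2\Big).
\end{equation}
Thus $J_{xy}=\beta\kappa\sum_{j=j(x,y)}^k\lambda^{2j}$, where $j(x,y)$ is the
level of the smallest block containing $x$ and $y$. A block of level $j$ plays
the role of a cube of side $2^{j/d}$. The critical point $\beta_c$ is the
supremum of those $\beta$ for which $\chi$ stays bounded as $k\to\infty$.

Our main result is that both chains slow down polynomially in dimension four,
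and even slightly above it, where the specific heat is bounded.

\begin{theorem}\label{thm:main}
There are absolute constants $a,\delta>0$ such that the following hold for the
hierarchical Ising model with $4\leq d\leq4+\delta$ and $\beta=\beta_c$.
\begin{enumerate}
\item\label{it:heat} $C_H=O(\log n)$ for $d=4$, and $C_H=O(1)$ for $d>4$.
\item\label{it:sw} The Swendsen-Wang algorithm has $\Trel,\Tmix=\Omega(n^a)$.
\item\label{it:sb} The single-bond dynamics has $\Trel,\Tmix=\Omega(|E|\,n^a)$.
\end{enumerate}
The implicit constants may depend on $d$.
\end{theorem}

In terms of exponents, $z\geq ad>0=\alpha/\nu$. Our constant $a$ is small, and
we do not determine $z$. The proof uses the hierarchical structure in an
essential way, and it does not decide the corresponding question on
$\mathbb Z^4$.

Section~\ref{sec:approach} relates the problem to broadcasting on a tree and
states the main lemmas. Section~\ref{sec:gibbs} treats the Gibbs distribution
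at $\beta_c$ and proves Part~\ref{it:heat}. In Section~\ref{sec:clusters} we
show that the bonds inside a large block carry information about the field on
it. We construct a slowly varying function of the bonds in
Section~\ref{sec:test}, and deduce Parts~\ref{it:sw} and~\ref{it:sb} in
Section~\ref{sec:slow}.

\section{Proof Approach}\label{sec:approach}

\subsection{The Critical Point}

In the model of depth $j$, write $X$ for the variable $X_B$ of the top block.
Let $v_j=\E X^2$ and $Z_j(t)=\E e^{tX}$. By the model \emph{with field $t$} we
mean \eqref{eq:gibbs} reweighted by $e^{tX}$. The first lemma says that the
critical model is asymptotically Gaussian. For $d=4$ this is a theorem of Hara,
Hattori and Watanabe \cite{HHW}.

\begin{lemma}\label{lem:critical}
Let $d\geq4$ and $\beta=\beta_c$. Then $v_j\geq1$ for all $j$. As $j\to\infty$,
we have $v_j\to1$ and $Z_j(t)\to e^{t^2/2}$ for every real $t$.
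\end{lemma}

The second lemma contains Part~\ref{it:heat} of Theorem~\ref{thm:main}. It also
shows that putting weights in the Li-Sokal test function does not help.

\begin{lemma}\label{lem:linear}
Let $d\geq4$ and $\beta=\beta_c$. Let $b_n=\log n$ for $d=4$ and $b_n=1$ for
$d>4$. Then $C_H=O(b_n)$, and
$\Var(\sum_e a_e\omega_e)=O(b_n)\sum_e a_e^2p_e$ uniformly over real weights
$a_e$.
\end{lemma}

\subsection{Connections to Broadcasting on a Tree}\label{sec:broadcast}

We use the Hubbard-Stratonovich transformation. Given $\sigma$, let
$\xi_B\sim N(\sqrt\kappa X_B,1)$, independently for all blocks of level at
least $1$ and independently of the bonds. The joint density of $(\sigma,\xi)$
is proportional to
\begin{equation}\label{eq:joint}
\prod_B\exp\big(-\xi_B^2/2+\sqrt\kappa\,\xi_BX_B\big).
\end{equation}
Let $\tau>0$ be given by $\tau^2=(2-c)/(2c-2)$. Define $\psi_B$, from the top
down, by
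\[
\psi_B=\lambda\big(\psi_{\mathrm{parent}(B)}+\sqrt\kappa\,\xi_B/\tau\big),
\]
where the parent's value is $0$ for the top block. If $B_1,B_2$ are the
children of $B$, then $X_B=\lambda(X_{B_1}+X_{B_2})$. So the factors of
\eqref{eq:joint} belonging to $B$ and its ancestors depend on the spins in
$B_i$ only through $\exp(\tau\psi_BX_{B_i})$. Consequently, given $\psi_B$, the
two children are independent copies of the smaller model with field
$\tau\psi_B$, and they are independent of everything outside $B$.

This makes $(\psi_B)$ a broadcast process on the tree of blocks. The kernel from
a parent to a child of level $j$ is
\begin{equation}\label{eq:kernel}
K_jg(\psi)=\E\,g\big(\lambda\psi+\lambda(\kappa X+\sqrt\kappa\,\zeta)/\tau\big),
\end{equation}
where $X$ comes from the model of depth $j$ with field $\tau\psi$, and $\zeta$
is an independent standard Gaussian. The kernel is \emph{symmetric}, meaning
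that it commutes with $\psi\mapsto-\psi$. If $X$ is replaced by
$N(\tau\psi,1)$, then \eqref{eq:kernel} becomes the Ornstein-Uhlenbeck kernel
\[
P_\rho g(\psi)=\E\,g\big(\rho\psi+\sqrt{1-\rho^2}\,\zeta\big),\qquad
\rho=c^{-1/2}.
\]
We write $P$ for this kernel at $d=4$, where $\rho=2^{-1/4}$. Let $\av g$ be the
standard Gaussian mean of $g$, and let $H(\psi)=(\psi^2-1)/\sqrt2$. The kernel
$P$ is self-adjoint for the Gaussian measure, and
\begin{equation}\label{eq:hermite}
PH=2^{-1/2}H,\qquad \av H=0,\qquad \av{H^2}=1,\qquad \av{H^3}=2\sqrt2.
\end{equation}

For $b>0$ let $\norm g_b=\sup_\psi|g(\psi)|e^{-b|\psi|}$, and abbreviate
$\norm g=\norm g_1$. For two kernels, let
\[
\mathrm{dist}_b(K,K')=\sup\{\norm{Kg-K'g}_{0.9b}:\norm g_b\leq1\}.
\]
A \emph{neighborhood} of $P$ is a set of symmetric kernels $K$ defined by
finitely many conditions $\mathrm{dist}_b(K,P)<\delta_b$ with $\delta_b>0$.

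\begin{lemma}\label{lem:kernels}
Fix $b>0$. For $d\geq4$ and $\beta=\beta_c$, we have
$\mathrm{dist}_b(K_j,P_\rho)\to0$ as $j\to\infty$. Moreover,
$\mathrm{dist}_b(P_\rho,P)\to0$ as $d\downarrow4$.
\end{lemma}

The bonds cannot see the sign of the field, but they do see its size. For a
cluster $C$ in the model of depth $j$, let $s_C=\sqrt\beta\lambda^j|C|$, and
let $Y=\sum_Cs_C^2$. We write $\E_t$ for the expectation when $\sigma$ is drawn
from the model with field $t$ and $\omega$ is obtained by the bond step.

\begin{lemma}\label{lem:leaf}
There is an absolute constant $M\geq1$ such that the following holds for
$4\leq d\leq9/2$ and $\beta=\beta_c$. For infinitely many depths $j$, the even
functions $m_1(\psi)=\E_{\tau\psi}Y$ and $m_2(\psi)=\E_{\tau\psi}Y^2$ satisfy
\begin{equation}\label{eq:leaf}
\norm{m_1}\leq M,\qquad \norm{m_2}\leq M,\qquad \av{m_1H}\geq1/M.
\end{equation}
\end{lemma}

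The last lemma is the main tool. It gives an estimator of $\psi_B^2$ whose
quality does not deteriorate with the height of $B$, and whose gradient is
exponentially small.

\begin{lemma}\label{lem:test}
For every $M\geq1$ there are positive integers $\ell,\ell_1$, a number
$\eps\in(0,1)$ and a neighborhood $\mathcal U$ of $P$ with the following
property. Consider a broadcast process on a complete binary tree, with one
kernel from $\mathcal U$ for each level. Suppose that the leaves carry
variables $f_i$ which are independent given the process, with a common
conditional law depending only on $|\psi_i|$. Suppose also that their first two
conditional moments $m_1,m_2$ satisfy \eqref{eq:leaf}.

Then for every node $B$ of height $\ell_1+h\ell$, where $h\geq0$ is an integer,
there is a multilinear polynomial $F$ in the variables $f_i$ below $B$ such that
\[
\big\|\E[F\mid\psi_B=\cdot\,]-\eps H\big\|\leq\frac{\eps}{100},\qquad
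\big\|\E[\,|\nabla F|^2\mid\psi_B=\cdot\,]\big\|\leq2(1-\eps^2)^h.
\]
Here $|\nabla F|^2=\sum_i(\partial F/\partial f_i)^2$.
\end{lemma}

\subsection{Proof Sketches}

{\bf Why linear functions fail:} The bonds see only even functions of $\psi$.
On these, the leading nontrivial eigenvalue of $P_\rho$ is $\rho^2$. A linear
estimator on the binary tree succeeds when $2\rho^4>1$, which is the
Kesten-Stigum condition \cite{KS}. At $d=4$ we have $2\rho^4=1$. A normalized
sum of estimators then keeps its signal and its gradient, but its variance grows
by a constant at each level. This is the logarithm in Lemma~\ref{lem:linear}.

{\bf The nonlinear recursion:} We combine $2^\ell$ estimators, each with signal
$\eps H$ and second moment $V$, by adding a small quadratic form to their
normalized sum. Since $\av{H^3}>0$, the quadratic form increases the signal. We
then scale the signal back to $\eps H$. To leading order, the new second moment
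is $V+\ell\eps^2\Delta(V)$, where
\begin{equation}\label{eq:drift}
\Delta(V)=\tfrac12+\tfrac14V^2-\sqrt2\,V,
\end{equation}
and the squared gradient is multiplied by $1-\ell\eps^2(\sqrt2-V/2)$. Because
$\Delta(1)<0$, the region $V\leq1$ is invariant, and in this region the
gradient contracts.

That nonlinear estimators can beat the Kesten-Stigum bound goes back to Mossel
\cite{Mossel}. Sly \cite{Sly} showed, for the Potts channel, that this is
governed by the second-order term of the recursion at the threshold. Recursive
estimators were used as test functions for Glauber dynamics on trees by Berger,
Kenyon, Mossel and Peres \cite{BKMP}. Our construction uses both ideas.

{\bf Starting the recursion:} The gain per round is of order $\eps^2$, so we can
start only at a level where the kernels are very close to $P$. At that level we
need an estimator whose quality does not depend on the level. Lemma~\ref{lem:leaf}
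provides one, because the clusters cannot all be small on the scale of $X$.

\section{The Gibbs Distribution at the Critical Point}\label{sec:gibbs}

\subsection{Correlation inequalities}

We use the following facts about finite ferromagnetic Ising models with zero
field. Let $G_{xy}=\E\sigma_x\sigma_y$. Let $X$ be a linear combination of the
spins with nonnegative coefficients, with variance $v$, fourth cumulant $k_4$
and moment generating function $Z$.
\begin{itemize}
\item Products of spins have nonnegative means and covariances, so their means
increase with the couplings (Griffiths' inequalities). The random-cluster
distribution is stochastically increasing in the couplings, and increasing
functions are positively correlated under it (the FKG inequality). See
\cite{Grimmett}.
\item The joint cumulant $U_4$ of $\sigma_{x_1},\dots,\sigma_{x_4}$ satisfies
the inequalities of Aizenman \cite{Aizenman} and Lebowitz \cite{Lebowitz},
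\begin{equation}\label{eq:tree}
-2\sum_yG_{x_1y}G_{x_2y}G_{x_3y}G_{x_4y}\leq U_4\leq0.
\end{equation}
\item By the GHS inequality \cite{GHS} and the Lee-Yang bounds of Newman
\cite{Newman}, for all real $t$,
\begin{equation}\label{eq:ghs}
(\ln Z)''(t)\leq v,\qquad
\frac{vt^2}2+\frac{k_4t^4}{24}\leq\ln Z(t)\leq\frac{vt^2}2.
\end{equation}
In particular, with field $t$ the variable $X$ has mean at most $v|t|$ in
absolute value, and it is sub-Gaussian with variance parameter $v$.
\end{itemize}

\subsection{Gaussian limit: Proof of Lemma~\ref{lem:critical}}\label{sec:interp}

For $u\in[0,\kappa]$, consider the model of depth $j+1$ in which the top term of
\eqref{eq:gibbs} is $uX^2/2$. We call it the \emph{interpolating model}. Let
$v(u)$ and $k_4(u)$ be the variance and the fourth cumulant of $X$ in it. Then
$v(0)=cv_j/2$ and $v(\kappa)=v_{j+1}$. Also $v'=\frac12\Var(X^2)=v^2+k_4/2$, so
\begin{equation}\label{eq:flow}
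\Big(\frac1v\Big)'=-1+\frac{|k_4|}{2v^2},\qquad
\frac1{v_{j+1}}-1=\frac2c\Big(\frac1{v_j}-1\Big)
+\int_0^\kappa\frac{|k_4|}{2v^2}\,du.
\end{equation}
The susceptibility at depth $j$ is $v_j(2/c)^j/\beta$. By \eqref{eq:flow}, if
$v_j<1$ for some $j$, then the same holds at all later depths, $v_i\to0$, and
the susceptibility is bounded.

Suppose that $v_j\to1$ at some $\beta^*$. Then $v_j\geq1$ for all $j$, and the
susceptibility diverges at $\beta^*$. Since $v_j/\beta$ increases with $\beta$,
every $\beta<\beta^*$ has $v_j<1$ for large $j$. Hence $\beta^*=\beta_c$. It
remains to find some $\beta^*$ at which the two limits in the lemma hold.

\textbf{Case I: $d=4$.} The main theorem of \cite{HHW}, whose proof is computer
assisted, states that there is a value of $\beta$ at which $X$ converges in law
to the Gaussian fixed point. In our normalization this fixed point is $N(0,1)$.
Since $\E X^4\leq3v_j^2$, the Paley-Zygmund inequality gives
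$\Pr(X^2\geq v_j/2)\geq1/12$, so $v_j$ is bounded. By \eqref{eq:ghs} the laws
are uniformly sub-Gaussian, and both limits follow.

\textbf{Case II: $d>4$.} Let $q=2/c^2<1$. The interpolating model is
vertex-transitive, so summing \eqref{eq:tree} gives
\begin{equation}\label{eq:k4}
|k_4(u)|\leq2v(u)^4\beta^{-2}q^{j+1}.
\end{equation}
As a function of $\beta$, the variance $v_j$ is continuous and increases
strictly from $0$ to $\infty$. So for large $j$ the set
$I_j=\{\beta:1-4q^j\leq1/v_j\leq1\}$ is a nonempty compact interval. On $I_j$
we have $\beta=v_0\geq1$.

At the left endpoint of $I_j$, \eqref{eq:flow} gives $v_{j+1}\leq1$. At the
right endpoint, $1/v(u)\geq1/v(0)-\kappa=1-8q^j/c\geq1/2$ for large $j$. Then
\eqref{eq:flow} and \eqref{eq:k4} give
\[
1/v_{j+1}-1\leq-4(1+\kappa)q^j+4\kappa q^j\leq-4q^{j+1}.
\]
Thus $I_{j+1}\subseteq I_j$ for all large $j$. At a point $\beta^*$ common to
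these intervals, $v_j\to1$, and the fourth cumulant tends to $0$ by
\eqref{eq:k4}. Now \eqref{eq:ghs} gives $Z_j(t)\to e^{t^2/2}$. \qed

\subsection{Linear statistics: Proof of Lemma~\ref{lem:linear}}

The entry $G_{xy}$ depends only on $j(x,y)$, so $G$ is diagonal in the Haar
basis. Let $B$ have level $j$ and children $B_1,B_2$. Conditioning on $\psi_B$
and using \eqref{eq:ghs}, we get $\E(X_{B_1}-X_{B_2})^2\leq2v_{j-1}=O(1)$. So
the eigenvalue of $\mathbf 1_{B_1}-\mathbf 1_{B_2}$ is $O((2/c)^j)$, and there
are $n2^{-j}$ such vectors. The constant vector has eigenvalue $O((2/c)^k)$.
Therefore, for every $x$,
\[
\sum_yG_{xy}^2=\frac1n\operatorname{tr}G^2
=O\Big(\sum_{j=1}^k(2/c^2)^j\Big)=O(b_n).
\]
Take real weights $\gamma_{xy}$, and let $\bar\gamma_x=\sum_y|\gamma_{xy}|$. By
Griffiths' inequalities and \eqref{eq:tree},
\[
0\leq\Cov(\sigma_x\sigma_y,\sigma_{x'}\sigma_{y'})
\leq G_{xx'}G_{yy'}+G_{xy'}G_{yx'}
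\leq\tfrac12\big(G_{xx'}^2+G_{yy'}^2+G_{xy'}^2+G_{yx'}^2\big).
\]
It follows that
\[
\Var\Big(\sum_{xy\in E}\gamma_{xy}\sigma_x\sigma_y\Big)
\leq\frac12\sum_{x,x'}\bar\gamma_x\bar\gamma_{x'}G_{xx'}^2
=O(b_n)\sum_x\bar\gamma_x^2.
\]
We have $\sum_yJ_{xy}\leq\beta\kappa\sum_j(c/2)^j=O(1)$, so $\gamma=J$ gives
$C_H=O(b_n)$. For the second claim, the conditional variance of
$\sum_ea_e\omega_e$ given $\sigma$ is at most $\sum_ea_e^2p_e$. The conditional
mean is, up to a constant, the sum above with $\gamma_e=a_ep_e/2$. For these
weights, the Cauchy-Schwarz inequality gives
$\sum_x\bar\gamma_x^2=O(\sum_ea_e^2p_e)$. \qed

\subsection{Convergence of the kernels: Proof of Lemma~\ref{lem:kernels}}

By \eqref{eq:kernel} and \eqref{eq:ghs}, for each $b>0$ there is a constant
$C_b$ such that
\[
K_j(e^{b|\cdot|})(\psi)\leq C_b\exp\big(b\lambda(1+\kappa v_j)|\psi|\big).
\]
Here $\lambda(1+\kappa v_j)\to\rho\leq2^{-1/4}<0.85$. So the right side is at
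most $C_be^{0.85b|\psi|}$ for large $j$. The same bound holds for $P_\rho$,
uniformly in $\rho\leq2^{-1/4}$. Hence the values $|\psi|>R$ contribute at most
$2C_be^{-0.05bR}$ to either distance.

Next let $\psi_j\to\psi$. By Lemma~\ref{lem:critical}, the law of $X$ at depth
$j$ with field $\tau\psi_j$ converges weakly to $N(\tau\psi,1)$. Adding the
independent Gaussian in \eqref{eq:kernel} turns this into convergence in total
variation. Thus $K_j(\psi,\cdot)-P_\rho(\psi,\cdot)\to0$ in total variation,
uniformly for $|\psi|\leq R$. The same is true of
$P_\rho(\psi,\cdot)-P(\psi,\cdot)$ as $d\downarrow4$. By the Cauchy-Schwarz
inequality and the exponential bound with $2b$ in place of $b$, the contribution
of $|\psi|\leq R$ tends to $0$ in both cases. Now let $R\to\infty$. \qed

\section{Random-Cluster Lemmas}\label{sec:clusters}

In this section $4\leq d\leq9/2$ and $\beta=\beta_c$. Then $1/2\leq\tau\leq1$.
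Let $S=\E\sum_Cs_C^4$, and write $S_j$ for its value at depth $j$. With zero
field, $X$ is a sum of the $s_C$ with independent uniform signs. Hence
\begin{equation}\label{eq:varY}
\E Y=v,\qquad 3\Var Y=2S+k_4.
\end{equation}
These identities also hold in the interpolating model.

\subsection{Existence of large clusters}

If all clusters were small, then $\E\sum_Cs_C^3$ would grow geometrically with
the depth, which is impossible. We prove this with a truncated third moment.
Hutchcroft \cite{Hutchcroft} follows cluster moments through a similar
interpolation for hierarchical percolation.

\begin{lemma}\label{lem:large}
There is an absolute constant $c_0>0$ such that $S_j\geq c_0$ for infinitely
many $j$.
\end{lemma}

\begin{proof}
For $s\geq0$, let
\[
\phi(s)=s-\tanh s,\qquad w(s)=\frac{s\tanh s}{1+\tanh s}=\frac{s(1-e^{-2s})}2.
\]
Both functions are superadditive. We have $\phi(s)\leq s^3/3$ and
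$s^2-s^3\leq w(s)\leq s^2$. Since $\phi'(s)/s^2=(\tanh s)^2/s^2$ decreases, we
also have $s\phi'(s)\leq3\phi(s)$. With $T=\tanh s$ and $T'=\tanh s'$, the
addition formula gives
\begin{equation}\label{eq:merge}
ss'\big(\phi(s+s')-\phi(s)-\phi(s')\big)=ss'\,\frac{TT'(T+T')}{1+TT'}
\geq s\phi'(s)w(s')+s'\phi'(s')w(s).
\end{equation}
We will also need
\begin{equation}\label{eq:pointwise}
s\phi'(s)\mathbf 1_{s\leq10}+\tfrac32\big(3\phi(s)-s\phi'(s)\big)\geq2.8\,\phi(s).
\end{equation}
For $s\leq10$ this follows from $s\phi'\leq3\phi$. For $s>10$ it follows from
$1.7\phi(s)\geq1.7(s-1)\geq1.5s\geq1.5s\phi'(s)$.

For $\eta>0$, put $y_C=s_C/\eta$ and
\[
\Phi_\eta=\eta^3\sum_C\phi(y_C),\qquad W_\eta=\eta^2\sum_Cw(y_C).
\]
By superadditivity, both are increasing functions of $\omega$. Also
$\eta\,\partial_\eta\Phi_\eta=\eta^3\sum_C(3\phi(y_C)-y_C\phi'(y_C))\geq0$. Let
$\eta_0=1/100$, and let $A_j=\E\Phi_{\eta_0}>0$ at depth $j$.

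Suppose that $S_j<c_0$ for all large $j$, where $c_0$ will be chosen below. Take
$j$ large, so that also $v_{j+1}\leq2$, and consider the interpolating model of
Section~\ref{sec:interp}. Put
\[
\bar v(u)=\frac1{2/c-u},\qquad
\eta(u)=\lambda\eta_0\big(\bar v(u)/\bar v(0)\big)^{3/2}.
\]
Then $\eta'/\eta=\frac32\bar v$ and
$\eta_0/2\leq\eta(u)\leq\eta(\kappa)=\sqrt2\eta_0/c\leq\eta_0$. By
\eqref{eq:flow} and $v_{j+1}\geq1$, we have $1/v(u)\leq1+\kappa-u$. That is,
$v(u)\geq\bar v(u)$. Note also that $\bar v(u)\geq c/2>0.7$.

Raising $J_{xy}$ by $\epsilon'$ has the same effect on the clusters as adding a
parallel bond of weight $e^{2\epsilon'}-1$. Opening that bond carries an extra
factor $1/2$ when it joins two clusters. So for an increasing function $\Phi$ of
the partition into clusters,
\[
\frac{\partial\,\E\Phi}{\partial J_{xy}}
=\E[\Phi(\omega\cup xy)-\Phi(\omega)]+\Cov(\Phi,\mathbf 1_{x\leftrightarrow y})
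\geq\E[\Phi(\omega\cup xy)-\Phi(\omega)],
\]
by the FKG inequality. Every coupling has derivative $\beta\lambda^{2j+2}$ in
$u$. Summing over pairs and using \eqref{eq:merge}, we get, for fixed $\eta$,
\[
\partial_u\E\Phi_\eta
\geq\E\sum_C\eta^3y_C\phi'(y_C)\sum_{C'\neq C}\eta^2w(y_{C'})
\geq\E\sum_{C:\,y_C\leq10}\eta^3y_C\phi'(y_C)\,(\bar v-R),
\]
where $R=(\bar v-W_\eta)_++100\eta^2$. Now let $\eta=\eta(u)$ vary as well. By
\eqref{eq:pointwise} and $s\phi'\leq3\phi$,
\[
\frac d{du}\E\Phi_{\eta(u)}\geq2.8\,\bar v\,\E\Phi_\eta-3\,\E[\Phi_\eta R]
\geq(2.8\,\bar v-3\,\E R)\,\E\Phi_\eta.
\]
The last step is the FKG inequality, as $R$ is decreasing in $\omega$.

By monotonicity in the couplings, the interpolating model has $S<c_0$ and
$v\leq2$. So $\Var Y\leq c_0$ by \eqref{eq:varY}, and
$\E\sum_Cs_C^3\leq\sqrt{2c_0}$ by the Cauchy-Schwarz inequality. Since
$W_\eta\geq Y-\sum_Cs_C^3/\eta$ and $\bar v\leq\E Y$,
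\[
\E R\leq\sqrt{c_0}+200\sqrt{2c_0}+0.01\leq0.02
\]
for a small enough absolute constant $c_0$. Thus
$\frac d{du}\ln\E\Phi_{\eta(u)}\geq2.7\,\bar v(u)$.

At $u=0$ the model consists of two independent copies of depth $j$, with the
sizes $s_C$ multiplied by $\lambda$. So $\E\Phi_{\eta(0)}=2\lambda^3A_j$. At
$u=\kappa$ we have $\E\Phi_{\eta(\kappa)}\leq A_{j+1}$. Since
$\int_0^\kappa\bar v\,du=\ln(2/c)$,
\[
A_{j+1}\geq2\lambda^3(2/c)^{2.7}A_j=2^{2.4/d-1/2}A_j\geq2^{1/30}A_j.
\]
This holds for all large $j$, which contradicts
$A_j\leq\frac13\E\sum_Cs_C^3\leq\sqrt{2c_0}$.
\end{proof}

\subsection{The initial estimator: Proof of Lemma~\ref{lem:leaf}}

By Lemmas~\ref{lem:critical} and~\ref{lem:large}, infinitely many depths have
$v_j\leq2$, $|k_4|\leq c_0$ and $S_j\geq c_0$. Fix one of them. Then
$\Var_0Y\geq c_0/3$ by \eqref{eq:varY}. All constants below are absolute.

With field $t$, the cluster signs given $\omega$ are independent, with means
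$\tanh(ts_C)$. So $\E_t[X^2\mid\omega]\geq Y$, and by \eqref{eq:ghs},
$\E_tY^2\leq\E_tX^4=O(1+t^4)$. This bounds $\norm{m_1}$ and $\norm{m_2}$.

The field reweights the law of $\omega$ by $\prod_C\cosh(ts_C)$. The result is a
marginal of the random-cluster distribution with one extra vertex, joined to all
the others by couplings proportional to $|t|$. Since $Y$ is increasing,
$m_1(\psi)$ is a nondecreasing function of $|\psi|$. Moreover,
\[
\E_tY-\E_0Y=\Cov_0(Y,\cosh tX)/Z_j(t).
\]
Each $\E_0[X^{2r}\mid\omega]$ is increasing in $\omega$, and it equals $Y$ for
$r=1$. Expanding the hyperbolic cosine and using the FKG inequality, we see that
the covariance is at least $\frac12t^2\Var_0Y$. Hence $m_1(1)-m_1(0)\geq c_1$
for a constant $c_1>0$.

For $|t|\leq1$, the covariance is at most $\E_0[Y(\cosh tX-1)]=O(t^2)$. So there
is a constant $r_0\in(0,1/2)$ with $m_1(r_0)-m_1(0)\leq c_1/2$. Let $\psi,\psi'$
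be independent standard Gaussians. Then
\[
\av{m_1H}=\tfrac12\,\E\big[(m_1(\psi)-m_1(\psi'))(H(\psi)-H(\psi'))\big].
\]
The integrand is nonnegative, and it is at least $c_1/4$ when $|\psi|\geq1$ and
$|\psi'|\leq r_0$. This gives the last bound in \eqref{eq:leaf}. \qed

\section{Constructing the Test Function}\label{sec:test}

In this section we prove Lemma~\ref{lem:test}. By symmetry, all the functions of
$\psi$ that arise are even.

\subsection{Two estimates for the kernels}

\begin{lemma}\label{lem:spectral}
There is an absolute constant $C$ such that, for even $g$ and $r\geq4$,
\[
\big\|P^rg-\av g-2^{-r/2}\av{gH}H\big\|\leq C2^{-r}\norm g.
\]
\end{lemma}

\begin{proof}
Fix $\psi$. The function $\rho\mapsto P_\rho g(\psi)$ is smooth and even on
$[-1/2,1/2]$. By Mehler's formula, its Taylor expansion at $0$ begins with
$\av g+\rho^2\av{gH}H(\psi)$. Differentiating the Gaussian density shows that
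its fourth derivative is at most $\norm g\,e^{|\psi|/2}$ times a fixed
polynomial in $|\psi|$. This is $O(\norm g\,e^{|\psi|})$. Apply Taylor's theorem
at $\rho=2^{-r/4}$.
\end{proof}

Fix an integer $\ell\geq14$ so large that, for even $g$ with $\av g=0$,
\begin{equation}\label{eq:contract}
\norm{P^\ell g}\leq\tfrac12\norm g,\qquad\text{and}\qquad
2^{\ell/2}\norm{P^\ell g}\leq\tfrac12\norm g\quad\text{if also }\av{gH}=0.
\end{equation}

\begin{lemma}\label{lem:multi}
Fix $r\geq14$ and $p\leq4$. Let $i_1,\dots,i_p$ be distinct nodes $r$
generations below $B$, and let
\[
T(g_1,\dots,g_p)=\E[g_1(\psi_{i_1})\cdots g_p(\psi_{i_p})\mid\psi_B=\cdot\,].
\]
If all kernels equal $P$, then $T$ is a bounded multilinear map for the norm
$\norm\cdot$. If they lie in a small enough neighborhood of $P$, then $T$ is as
close as we wish to this map in operator norm.
\end{lemma}

\begin{proof}
We compute $T$ from the bottom up. At each node we apply the kernel to the
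functions at its children and multiply the results. The kernel $P$ is bounded
from $\norm\cdot_b$ to $\norm\cdot_{0.9b}$, and
$\norm{gg'}_{b+b'}\leq\norm g_b\norm{g'}_{b'}$. So at a node $r'$ generations
above $p'$ of the chosen nodes, the function is bounded in the norm with
$b=p'\,0.9^{r'}$. At $B$ this value is at most $4\cdot0.9^{14}<1$. Only finitely
many values of $b$ occur, so the second claim follows by replacing the kernels
one at a time.
\end{proof}

\subsection{Tracking one round of the recursion}

Let $F$ be a multilinear polynomial in the leaf variables below a node. Its
\emph{profile} consists of the conditional expectations $m_1,m_2,m_\nabla$ of
$F$, $F^2$ and $|\nabla F|^2$, given the value of $\psi$ at that node. Put
$V=\av{m_2}$ and $D=\av{m_\nabla}$. We call $F$ \emph{$(\eps,\theta)$-good} if
\begin{equation}\label{eq:good}
\begin{gathered}
\av{m_1}=0,\qquad\av{m_1H}=\eps,\qquad V\leq1,\\
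\norm{m_1-\eps H}\leq\theta\eps,\qquad\norm{m_2-V}\leq\theta,\qquad
\norm{m_\nabla-D}\leq\theta D.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:round}
There is $\theta\in(0,1/100]$ such that, for every $\eps\in(0,\theta]$, the
following holds when the kernels lie in a small enough neighborhood of $P$.
Suppose that the $N=2^\ell$ nodes $\ell$ generations below $B$ carry
$(\eps,\theta)$-good polynomials $F_1,\dots,F_N$ with a common profile. Then $B$
carries an $(\eps,\theta)$-good polynomial $F'$ with $D'\leq(1-\eps^2)D$.
\end{lemma}

\begin{proof}
In this proof, $O(\cdot)$ hides constants that depend only on $\ell$. For
functions it refers to the norm $\norm\cdot$. For $i\neq i'$, let
$r=r(i,i')\in\{1,\dots,\ell\}$ be the number of generations up to their common
ancestor. Each $i$ has $2^{r-1}$ partners with a given $r$, so
\begin{equation}\label{eq:count}
\sum_{i'\neq i}2^{-r}=\frac\ell2,\qquad\sum_{i<i'}2^{-r}=\frac{N\ell}4.
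\end{equation}
Define
\[
L=N^{-1/2}\sum_iF_i,\qquad Q=N^{-1/2}\sum_{i<i'}2^{-r/2}F_iF_{i'},\qquad
\widehat F=L+\eps Q.
\]
The $F_i$ involve disjoint sets of variables, so $\widehat F$ is multilinear.
Let $\widehat m_1,\widehat m_2,\widehat m_\nabla$ be its profile. The subtrees
are independent given $\psi_1,\dots,\psi_N$. So each of these three functions is
a finite linear combination of terms $T(g_1,\dots,g_p)$ as in
Lemma~\ref{lem:multi}, with arguments among $m_1,m_2,m_\nabla$.

First suppose that all kernels equal $P$. For a pair $i,i'$ we then have
$T(g,g')=P^{\ell-r}(P^rg\cdot P^rg')$. By \eqref{eq:hermite},
\begin{equation}\label{eq:pair}
\av{T(H,H)}=2^{-r},\qquad
\av{T(H,H)\,H}=2\sqrt2\cdot2^{-r}\,2^{-(\ell-r)/2},\qquad
\av{T(1,H)}=0.
\end{equation}
In the terms with $p\geq2$ we replace $m_1,m_2,m_\nabla$ by $\eps H,V,D$. The
errors are bounded by \eqref{eq:good} and Lemma~\ref{lem:multi}. Recall that
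$\eps\leq\theta$.

\medskip\noindent\textbf{The signal.} The conditional mean of $L$ is
$\eps H+2^{\ell/2}P^\ell(m_1-\eps H)$. The second term is orthogonal to $1$ and
$H$, and its norm is at most $\theta\eps/2$ by \eqref{eq:contract}. The
conditional mean of $\eps Q$ is $O(\eps^3)$. By \eqref{eq:count} and
\eqref{eq:pair}, its inner product with $H$ is
\[
2\sqrt2\,\eps^3N^{-1}\sum_{i<i'}2^{-r}+O(\theta\eps^3)
=\eps^3\big(\ell/\sqrt2+O(\theta)\big).
\]
Write $\av{\widehat m_1H}=\Lambda\eps$. Then $\av{\widehat m_1}=O(\eps^3)$ and
\begin{equation}\label{eq:signal}
\Lambda=1+\eps^2\big(\ell/\sqrt2+O(\theta)\big),\qquad
\norm{\widehat m_1-\av{\widehat m_1}-\Lambda\eps H}\leq\theta\eps/2+O(\eps^3).
\end{equation}

\medskip\noindent\textbf{The second moment.} We expand
$\widehat F^2=L^2+2\eps LQ+\eps^2Q^2$. The diagonal of $L^2$ contributes
$P^\ell m_2$. All the other contributions have norm $O(\eps^2)$, and their
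Gaussian means are as follows.
\begin{itemize}
\item The off-diagonal part of $L^2$ has mean
$2\eps^2N^{-1}\sum_{i<i'}2^{-r}+O(\theta\eps^2)=\eps^2(\ell/2+O(\theta))$.
\item In $LQ$, a monomial $F_i^2F_{i'}$ contributes
$V\eps\,T(1,H)+O(\theta\eps)$, which has mean $O(\theta\eps)$. A monomial with
three distinct indices contributes $O(\eps^3)$. So $2\eps LQ$ has mean
$O(\theta\eps^2)$.
\item In $Q^2$, the monomials $F_i^2F_{i'}^2$ contribute $\ell V^2/4+O(\theta)$
in total, by \eqref{eq:count}. Every other monomial has at least two indices
that occur only once, and so it contributes $O(\eps^2)$.
\end{itemize}
Together with \eqref{eq:contract}, this gives
\begin{equation}\label{eq:second}
\av{\widehat m_2}=V+\eps^2\big(\ell/2+\ell V^2/4+O(\theta)\big),\qquad
\norm{\widehat m_2-\av{\widehat m_2}}\leq\theta/2+O(\eps^2).
\end{equation}

\medskip\noindent\textbf{The gradient.} By the chain rule,
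\[
|\nabla\widehat F|^2=\frac1N\sum_i|\nabla F_i|^2\,(1+2\eps R_i+\eps^2R_i^2),
\qquad R_i=\sum_{i'\neq i}2^{-r/2}F_{i'}.
\]
The first term in the bracket contributes $P^\ell m_\nabla$. In the second, each
$|\nabla F_i|^2F_{i'}$ contributes $D\eps\,T(1,H)+O(\theta\eps D)$. So the second
term has norm $O(\eps^2D)$ and mean $O(\theta\eps^2D)$. In the third, the
diagonal of $R_i^2$ contributes $\eps^2D(\ell V/2+O(\theta))$ by
\eqref{eq:count}, and the rest contributes $O(\eps^4D)$. Hence
\begin{equation}\label{eq:gradient}
\av{\widehat m_\nabla}=D\big(1+\eps^2(\ell V/2+O(\theta))\big),\qquad
\norm{\widehat m_\nabla-\av{\widehat m_\nabla}}\leq D\big(\theta/2+O(\eps^2)\big).
\end{equation}

Now allow general kernels. By Lemma~\ref{lem:multi}, there is a neighborhood of
$P$, independent of the good profile, in which $\widehat m_1$ and
$\widehat m_2$ change by at most $\eps^4$ in norm, and $\widehat m_\nabla$ by at
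most $\eps^4D$. In this neighborhood all the estimates above remain valid.

\medskip\noindent\textbf{Normalization.} Let
$F'=(\widehat F-\av{\widehat m_1})/\Lambda$. It satisfies the two equalities in
\eqref{eq:good}. The centering changes $\widehat m_2$ by $O(\eps^4)$, and
$\Lambda^{-2}=1-\eps^2(\sqrt2\,\ell+O(\theta))$. With $\Delta$ as in
\eqref{eq:drift}, we obtain
\[
V'=V+\eps^2\big(\ell\Delta(V)+O(\theta)\big),\qquad
D'=D\Big(1-\eps^2\big(\ell(\sqrt2-V/2)+O(\theta)\big)\Big).
\]
Choose $\theta$ small in terms of $\ell$. Then $V+\eps^2\ell\Delta(V)$ is
increasing on $[0,1]$. Since $\Delta(1)=3/4-\sqrt2<0$, we get $V'\leq1$. Since
$\sqrt2-V/2>0.9$, we get $D'\leq(1-\eps^2)D$. Finally, $\Lambda=1+O(\eps^2)$,
$D'=(1+O(\eps^2))D$ and $\eps^2\leq\theta^2$. So the three norm bounds in
\eqref{eq:good} follow from those in \eqref{eq:signal}, \eqref{eq:second} and
\eqref{eq:gradient}.
\end{proof}

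\subsection{Proof of Lemma~\ref{lem:test}}

Take $\theta$ from Lemma~\ref{lem:round}. Let $m_1$ be the conditional mean of a
leaf variable. For a node of height $\ell_1\geq14$, let
$L=2^{-\ell_1/2}\sum_i(f_i-\av{m_1})$, where the sum is over the leaves below
the node. Let $m$ be the conditional mean of $L$.

If the kernels equal $P$, then Lemma~\ref{lem:spectral} gives
$\norm{m-\av{m_1H}H}\leq CM2^{-\ell_1/2}$. So we can choose $\ell_1$ in terms of
$M$ and $\theta$, and then a neighborhood of $P$, in which
\[
\av{mH}\geq\frac1{2M},\qquad \norm{m-\av m-\av{mH}H}\leq\theta\av{mH}.
\]
By Lemma~\ref{lem:multi}, we may also assume that the conditional second moment
of $L$ has norm bounded in terms of $M$ and $\ell_1$.

Let $F=\eps(L-\av m)/\av{mH}$. Its conditional second moment has norm
$O_{M,\ell_1}(\eps^2)$, and $|\nabla F|^2$ is a constant that is at most
$4M^2\eps^2$. So for small enough $\eps\leq\theta$, the polynomial $F$ is
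$(\eps,\theta)$-good with $D\leq1$. Fix such an $\eps$, and shrink the
neighborhood so that Lemma~\ref{lem:round} applies. After $h$ rounds we have a
good polynomial at height $\ell_1+h\ell$ with $D\leq(1-\eps^2)^h$. Both bounds in
the lemma now follow from \eqref{eq:good}. \qed

\section{Slow Mixing at the Critical Point}\label{sec:slow}

For a function $f$ of the bonds, let
$\partial_ef=f|_{\omega_e=1}-f|_{\omega_e=0}$. We use the following standard
bound.

\begin{lemma}\label{lem:variational}
Let $f(\omega)$ be nonconstant, and let $\Gamma=4\Var f/\sum_e\E(\partial_ef)^2$.
Then $\Trel\geq\Gamma$ for the Swendsen-Wang algorithm, and $\Trel\geq|E|\,\Gamma$
for the single-bond dynamics.
\end{lemma}

\begin{proof}
The Swendsen-Wang transition operator is $AA^*$, where $Af=\E[f\mid\sigma]$. So
its second eigenvalue is at least $\Var(Af)/\Var f$, and its spectral gap is at
most $\E\Var(f\mid\sigma)/\Var f$. The bonds are independent given $\sigma$, so
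the Efron-Stein inequality gives
$\E\Var(f\mid\sigma)\leq\frac14\sum_e\E(\partial_ef)^2$. For the single-bond
dynamics, the Dirichlet form of $f$ is
$|E|^{-1}\sum_e\E\Var(f\mid\omega_{E\setminus e})$, which is at most
$(4|E|)^{-1}\sum_e\E(\partial_ef)^2$.
\end{proof}

\begin{proof}[Proof of Parts~\ref{it:sw} and~\ref{it:sb} of Theorem~\ref{thm:main}]
Take $M$ from Lemma~\ref{lem:leaf}, and then $\ell,\ell_1,\eps,\mathcal U$ from
Lemma~\ref{lem:test}. None of these depends on $d$. By Lemma~\ref{lem:kernels},
there is $\delta\in(0,1/2]$ such that, for each $d\in[4,4+\delta]$, we have
$K_j\in\mathcal U$ for all large $j$. Fix such a $d$. Fix a depth $j_0$ at which
\eqref{eq:leaf} holds and beyond which all kernels lie in $\mathcal U$. We let
$k\to\infty$.

Consider a pair $e$ inside a block of level $j_0$. Its bond probability $p_e'$
in the model of depth $j_0$ is at most its bond probability $p_e$ in the model
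of depth $k$. Using independent coins, keep each open bond of this kind with
probability $p_e'/p_e$, and call the result $\omega'$. For a block $i$ of level
$j_0+1$, let $f_i$ be the value of $Y$ computed from $\omega'$ in the left child
of $i$. By Section~\ref{sec:broadcast}, the blocks of level at least $j_0+1$,
with these leaf variables, satisfy the hypotheses of Lemma~\ref{lem:test}.

Let $h$ be the largest integer with $j_0+1+\ell_1+h\ell\leq k$, and let $B$ be a
block of level $j_0+1+\ell_1+h\ell$. Let $F$ be the polynomial given by
Lemma~\ref{lem:test} at $B$. Our test function $f(\omega)$ is the average of $F$
over the coins.

The block $B$ lies $r<\ell$ generations below the top. By
Lemma~\ref{lem:kernels}, for each such $r$ the law of $\psi_B$ converges to
$N(0,1-\rho^{2r+2})$, together with its exponential moments. The limiting
variance lies in $[0.29,1]$, and it equals the limiting standard deviation of
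$H(\psi_B)$. So for large $k$,
\[
\Var H(\psi_B)\geq0.28^2,\qquad \E e^{2|\psi_B|}\leq16.
\]
The coins are independent of $(\sigma,\xi,\omega)$, so
$\E[f\mid\psi_B]=\E[F\mid\psi_B]$. By Lemma~\ref{lem:test},
\[
\sqrt{\Var f}\geq\sqrt{\Var\E[F\mid\psi_B]}\geq0.28\,\eps-0.04\,\eps>\eps/5.
\]

Each bond affects at most one of the $f_i$. The number of bonds that affect a
given $f_i$, and the range of $f_i$, are bounded in terms of $j_0$ and $d$.
Since $F$ is multilinear, Jensen's inequality and Lemma~\ref{lem:test} give
\[
\sum_e\E(\partial_ef)^2=O\big(\E|\nabla F|^2\big)=O\big((1-\eps^2)^h\big).
\]
As $h=k/\ell-O(1)$ and $n=2^k$, the right side is $O(n^{-a})$ with
$a=\eps^2/\ell$. Lemma~\ref{lem:variational} now gives both bounds on $\Trel$,
and the bounds on $\Tmix$ follow.
\end{proof}

\end{document}
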